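# Marks's coloring theorem needs determinacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marks used Borel determinacy to prove that for every $d\ge3$ some acyclic Borel graph of degree $d$ has no Borel $d$-coloring. We show that this theorem is not provable in Zermelo set theory with choice. Over second-order arithmetic, it is equivalent to the existence of countable models of Borel determinacy. The same statement for $\mathbf\Delta^1_{2n}$ colorings is equivalent to $\mathbf\Delta^1_{2n}$ determinacy, and for projective colorings it is equivalent to projective determinacy.

## 1. Introduction

Fix $d\ge 3$ and let $\Gamma=\langle s_1,\dots,s_d\mid s_i^2=1\rangle$. Let $G_d$ be the Schreier graph of the free part of the shift action on $\omega^\Gamma$. It is a $d$-regular Borel forest. Marks [M1] proved that $G_d$ has no Borel $d$-coloring, so Brooks's theorem fails for Borel graphs.

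His proof uses Borel determinacy, which requires uncountably many iterations of the power set [F1]. It has been open whether such a strong tool is needed; see [GV] and [TWW]. The best previous results are the following.

- Measurable and Baire measurable $d$-colorings always exist [CMT], so direct measure or category arguments cannot work. In contrast, Marks's companion theorem on perfect matchings has a measure-theoretic proof [Ku].
- Marks showed that the main lemma of [M1], for groups containing $\mathbb Z$, implies Borel determinacy. Hachtman showed that its $\Pi^1_2$ consequences do not; see [M2, around Question 2.18]. The coloring theorem is such a consequence.
- Towsner, Weisshaar and Westrick [TWW] showed that the coloring theorem fails in the model of hyperarithmetic sets. This left open whether it is provable in second-order arithmetic $\mathsf Z_2$.
- Rettich and Serafin [RS] showed that if the reals have a $\mathbf\Delta^1_2$ well-order, then locally countable Borel graphs have optimal $\mathbf\Delta^1_2$ colorings.

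### Results

A **system** is a triple $(X,E,\iota)$, where $E$ is a countable Borel equivalence relation with infinite classes on a standard Borel space $X$, and $\iota$ is a Borel involution of $X$, possibly with fixed points. A set is **independent** if it does not contain two distinct points $x,\iota x$. A **solution** is an independent set meeting every $E$-class. If classes are viewed as vertices and points as half-edges, a solution gives a sinkless orientation.

**Theorem A.** *$\mathsf Z_2$ proves that the following are equivalent.*

1. *$G_d$ has no Borel $d$-coloring.*
2. *Some Borel forest of maximum degree at most $d$ has no Borel $d$-coloring.*
3. *Some system has no Borel solution.*
4. *Let $B\subseteq 2^\omega\times2^\omega$ be Borel, and let $\mathcal F$ be a countable set of finitary Borel operations on $2^\omega$. Then there is a nonempty countable $M\subseteq2^\omega$, closed under $\mathcal F$, such that for each $z\in M$ one player in the game $B_z$ has a strategy in $M$ that wins every play in $M$ following it.*

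Let $\mathsf{ZC}$ be Zermelo set theory with choice. As in [AK], let $\mathsf{KP}^\gamma$ be Kripke–Platek set theory together with "$\gamma$ is well-ordered and $\mathcal P^\gamma(\omega)$ exists".

**Corollary B.** *None of (1)–(3) is provable in $\mathsf Z_2$, in $\mathsf{ZC}$, or in $\mathsf{KP}^\gamma$ for any recursive ordinal $\gamma\ge1$.*

In particular, choosing a different forest cannot avoid the need for strong axioms.

**Theorem C** (ZFC). *For each $n\ge1$, each of (1)–(3), with $\mathbf\Delta^1_{2n}$ colorings and solutions in place of Borel ones, is equivalent to $\mathbf\Delta^1_{2n}$ determinacy. Hence projective determinacy holds if and only if $G_3$ has no projective $3$-coloring.*

For example, collapse an inaccessible cardinal to $\omega_1$ over $L$. All projective sets are then measurable, Baire and Ramsey, but analytic determinacy fails. So $G_3$ has a $\mathbf\Delta^1_2$ $3$-coloring in that model.

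### Method

Our argument has two parallels with the proof of Weilacher's hierarchy theorem for locally checkable labelings [W]. He uses the winning condition of a comparison game, the Wadge game, to define the set to which Marks's lemma is applied. He also encodes an infinitary condition along an orbit by making the orbits that violate it easy to label.

Similar devices appear in our reversal of Marks's theorem. Each edge is oriented by the outcome of a comparison game between its ends. Classes that receive inconsistent roles in these games are easy to satisfy (§4). Every other class carries an invariant real that predicts the winner of each game. If determinacy fails, the class can refute its prediction and so win an edge (§§5–6).

The refutation adapts the diagram in Moschovakis's third periodicity theorem [Mo, 6E]. Playing on many boards in order to win on one is an idea from Blass's game semantics [Bl]. Earlier $\Pi^1_2$ statements about Borel functions with comparable strength are due to Friedman [F2].

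## 2. Tools

Throughout, $\mathbf\Delta$ is either the class of Borel sets or some $\mathbf\Delta^1_m$ with $m\ge2$. The $\mathbf\Delta$-measurable functions, or *$\mathbf\Delta$ functions*, are closed under composition and countable products. Measures are Borel probability measures unless stated otherwise. "Invariant" means $E$-invariant unless $\iota$ is mentioned. A map $f$ is *inner* if $f(x)\,E\,x$ for all $x$.

We use the Feldman–Moore and Lusin–Novikov theorems freely, along with the following facts about a countable Borel equivalence relation $E$ on $X$.

- **(T1)** A Borel family of finite subsets of classes has a Borel maximal disjoint subfamily [KM, 7.3]. Borel graphs of bounded degree have Borel maximal independent sets and finite Borel edge colorings [KST].
- **(T2)** If all classes are infinite, there is an inner Borel involution without fixed points [KM, 7.4].
- **(T3)** If $E$ has an invariant measure, then the ergodic invariant measures form a nonempty Borel set. There is an invariant Borel map $x\mapsto\mu_x$ onto this set such that, for each $\mu$ in it, $\mu_x=\mu$ for $\mu$-almost every $x$ [KM, 3.3].
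- **(T4)** If $E$ has no invariant measure, there is an inner Borel injection $f$ such that $X\setminus f(X)$ meets every class (Nadkarni; see [BK, §4.3]).

Call a Borel map $r:X\to\theta$ **balanced** if for each $j\in\theta$ there is a bounded-to-one inner Borel map $f_j:X\to r^{-1}(j)$. This property passes to invariant Borel subsets.

**Lemma 1.** *(a) If all classes are infinite and $\theta$ is countably infinite, a balanced $r:X\to\theta$ exists.*

*(b) If $r$ is balanced and $E$ has no invariant measure, then for each $j$ there is an inner Borel injection $X\to r^{-1}(j)$.*

*Proof.* (a) Take $\theta=\omega$ and $Y_0=X$. By (T2), split $Y_j=X_j\sqcup Y_{j+1}$ into two Borel sets exchanged by an inner involution. Then $X$ has a $2^{j+1}$-to-one inner Borel map onto $X_j$. Put $r=j$ on $X_j$, and $r=0$ on $\bigcap_jY_j$.

(b) Let $A=r^{-1}(j)$. An invariant measure $\nu$ for $E|A$ would give the finite nonzero invariant measure $S\mapsto\int|S\cap f_j^{-1}(y)|\,d\nu(y)$ on $X$. So (T4) gives an inner injection $f:A\to A$ such that $D=A\setminus f(A)$ meets every class.

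Choose an inner Borel $p:X\to D$ and a Borel $n:X\to\omega$ that is injective on each fiber of $p$. The sets $f^k(D)$ are disjoint, so $x\mapsto f^{n(x)}(p(x))$ is injective. ∎

**Decorations.** The following device turns $\mathbf\Delta$ data into Borel data. Given a system, let $F$ be the equivalence relation generated by $E$ and $\iota$. For a standard Borel space $S$, let $\tilde X$ consist of the pairs $(x,\xi)$ with $\xi:[x]_F\to S$. If a countable group $H$ generates $F$, then $\tilde X$ is naturally a Borel subset of $X\times S^H$.

Lift $E$ and $\iota$ to $\tilde X$ by moving $x$ and keeping $\xi$. This gives a system, and balanced maps lift to balanced maps. Any $\mathbf\Delta$ function $f:X\to S$ gives a $\mathbf\Delta$ injection
$$\hat f(x)=(x,f|[x]_F).$$
It commutes with $\iota$ and maps each $E$-class onto a lifted class.

## 3. From solutions to colorings

**Proposition 2.** *If every system has a solution in $\mathbf\Delta$, then every Borel forest of maximum degree at most $d$ has a $\mathbf\Delta$ $d$-coloring.*

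*Proof.* Call a set *large* if it meets every class in an infinite set. We first show that, in any system, a large $Y\in\mathbf\Delta$ has a large independent subset in $\mathbf\Delta$.

Suppose $Y$ is Borel. By Lemma 1(a), partition it into infinitely many large Borel sets, and refine $E|Y$ by this partition. Restrict $\iota$ to $Y$, fixing the points whose partners lie outside $Y$. A solution of this system is the required subset. For general $Y$, decorate by $1_Y$, keeping only those $\xi$ that equal $1$ infinitely often on each $E$-class in their domain. Apply the Borel case to $\{(x,\xi):\xi(x)=1\}$ and pull back.

By (T1), a Borel graph of bounded degree is generated by finitely many Borel involutions. Treating them in turn gives:

> If $E$ has infinite classes and $Q$ is a Borel graph of bounded degree, some $Q$-independent set in $\mathbf\Delta$ meets every $E$-class.

Now let $G$ be the forest. Removing a maximal independent set lowers the degree bound by one, so we may assume $d=3$. Let $I$ be a Borel maximal independent set and let $H=G-I$. The components of $H$ are paths. Call the two-way infinite ones *lines*. Call a vertex of $H$ *interior* if its $H$-degree is $2$, and *terminal* otherwise. An interior vertex $x$ has a unique neighbor $y(x)\in I$.

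Say that two distinct vertices of $I$ *interfere* if they are at distance at most $3$, or if both are adjacent to terminals of the same $H$-component. Interference has bounded degree. Apply the displayed statement with the lines as classes. We obtain $O\in\mathbf\Delta$, contained in the union of the lines and meeting each line, such that no two vertices of $D=y(O)$ interfere.

Let $N$ be the set of interior vertices $x$ with $y(x)\in D$, and put $I'=(I\setminus D)\cup N$. This set is independent. Indeed, $N$ has no neighbors in $I\setminus D$, and adjacent vertices of $N$ would give two vertices of $D$ at distance $3$.

In $G-I'$, vertices of $D$ are adjacent only to terminals. So no component of $G-I'$ contains two vertices of $D$, since a closest pair would interfere. A component missing $D$ is a subpath of an $H$-component. It is not a line, because $O\subseteq N$.

We can therefore root each component of $G-I'$ at its vertex of $D$, or else at its least endpoint in a fixed Borel linear order. Color by the parity of the distance to the root, and give $I'$ the third color. ∎

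## 4. A normal form for systems

A **reduction** of $(X,E,\iota)$ is a system $(X',E|X',\iota')$, with $X'$ invariant and Borel, such that a $\mathbf\Delta$ solution of the latter yields one of the former.

**Lemma 3.** *Let $k$ be an $\iota$-invariant Borel map from $X$ to a standard Borel space, and let $C$ be Borel and independent. Call $\{x,x'\}$ a splice if*
$$x\,E\,x',\qquad k(x)=k(x'),\qquad x\in C,\qquad x'\notin C.$$
*Let $X'$ be the union of the classes containing no splice. There is a reduction $(X',E|X',\iota')$ in which $k$ is $\iota'$-invariant. If $C$ contains exactly one point of each two-element $\iota$-orbit, the same holds for $\iota'$.*

*Proof.* Choose a Borel maximal disjoint family $\mathcal S$ of splices. Every class outside $X'$ contains a member of $\mathcal S$. Form the multigraph on $X$ whose edges are the members of $\mathcal S$ and the two-element $\iota$-orbits. Its components are alternating paths or cycles, and $k$ is constant on each.

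Points of $X'$ lie in no splice, so they are endpoints. Let $\iota'$ exchange two points of $X'$ that share a component, and fix the other points of $X'$. The path between two exchanged points begins and ends with an $\iota$-edge, so it has odd length. Under the extra hypothesis, membership in $C$ changes along every edge. This proves the last assertion.

Let $O'$ solve the new system. Each component contains at most one point of $O'$. If it contains one, put into $O$ the points at even distance from it. Otherwise put into $O$ the points of $C$ in that component. Then $O$ is independent, contains $O'$, and meets every member of $\mathcal S$. So $O$ is a solution, and it is in $\mathbf\Delta$ if $O'$ is. ∎

**Proposition 4.** *Let $\theta$ be a countable ordinal, and let $r:X\to\theta$ be Borel and surjective on every class. There are a reduction $(X',E|X',\iota')$ and an invariant Borel map $x\mapsto T_x\in2^\theta$ on $X'$ such that, whenever $y=\iota'x\ne x$,*
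$$r(x)=r(y)=\min\{i:T_x(i)\ne T_y(i)\}.\tag{NF}$$

*Proof.* We apply Lemma 3 three times, each time renaming the result $(X,E,\iota)$.

*First reduction.* Let $k(x)=\min(r(x),r(\iota x))$ and $C=\{x:k(x)<r(x)\}$. This set is independent. Suppose a class meets $C$. Choose $x\in C$ in that class with $j=k(x)$ least, and choose $x'\,E\,x$ with $r(x')=j$. Minimality gives $x'\notin C$, so $\{x,x'\}$ is a splice. Hence $k=r$ on the remaining classes, and $r$ becomes $\iota$-invariant.

*Second reduction.* Let $k=r$ and $C=\{x:x<\iota x\}$, for a Borel linear order $<$. On each remaining class, $1_C$ is constant on the points with $r=i$. Call its value $T_x(i)$. After this reduction, if $y=\iota x\neq x$, then $r(x)=r(y)$ and $T_x,T_y$ differ at $r(x)$.

*Third reduction.* Let $\ell(x)$ be the first place where $T_x$ and $T_{\iota x}$ differ, with $\ell(x)=r(x)$ if $\iota x=x$. Then $\ell\le r$. Put
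$$k(x)=T_x|\ell(x),\qquad C=\{x:\ T_x(\ell(x))=1\iff \ell(x)=r(x)\}.$$
The map $k$ is $\iota$-invariant, and $C$ contains exactly one point of each two-element $\iota$-orbit.

Suppose a class contains a point with $\ell<r$. Choose such an $x$ with $j=\ell(x)$ least, and choose $x'\,E\,x$ with $r(x')=j$. Then $\ell(x')=j$. So $k(x)=k(x')$, and exactly one of $x,x'$ lies in $C$. Thus the class contains a splice.

Hence $\ell=r$ on the remaining classes. The new involution preserves $T_x|r(x)$ and, on two-element orbits, changes $T_x(r(x))$. This is (NF). ∎

## 5. From refutations to solutions

Write $W=2^\omega$, and fix a countably infinite ordinal $\kappa$.

A **contest** is a set $R\subseteq W^2$. At each time $t\in\omega$, sides $0$ and $1$ each write a bit. Side $0$ wins if the resulting pair of sequences lies in $R$, and side $1$ wins otherwise. An **arena** is a family of contests $R_w$, indexed by $w\in\bigsqcup_{i<\kappa}2^i$.

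Regard $T\in2^\kappa$ as a prediction. Its **board** $i$ is the contest $R_{T|i}$. On that board, side $T(i)$ is the **champion** and the other side is the **challenger**. Let $V_{T,i}$ be the set of $(a,b)$ such that the challenger wins when he writes $a$ and the champion writes $b$. If $T$ and $T'$ first differ at $i$, then
$$(a,b)\in V_{T,i}\iff(b,a)\notin V_{T',i}.\tag{$*$}$$

A **causal map** is a continuous $\Phi:W^\kappa\to W^\kappa$ such that $\Phi(b)_i(t)$ depends only on the bits $b_j(t')$ with $t'<t$. Causal maps form a Polish space. We say that $\Phi$ **refutes** $T$ if
$$\forall b\in W^\kappa\ \exists i<\kappa\quad(\Phi(b)_i,b_i)\in V_{T,i}.$$
That is, a challenger playing all boards at once according to $\Phi$ always wins at least one.

We want each class to run a refutation on its edges. A class cannot in general select one edge for each board in a Borel way. In the presence of an invariant measure, it can instead reproduce the statistics of each board.

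**Lemma 5.** *In a system, let $X_i$, $i<\kappa$, be disjoint $\iota$-invariant Borel sets, each meeting every class. Let $x\mapsto\Phi_x$ be an invariant Borel assignment of causal maps. For an ergodic invariant measure $\mu$, let $\Phi_\mu$ be its almost sure value.*

*There is a Borel map $a:\bigcup_iX_i\to W$ with the following property. For every ergodic invariant $\mu$, there is a measure $\lambda$ on $W^\kappa$ such that, for all $i$, the law of $(a(x),a(\iota x))$ under $\mu(\cdot\mid X_i)$ equals the law of $(\Phi_\mu(b)_i,b_i)$ under $\lambda$.*

*Proof.* Assume that an invariant measure exists and that $X\subseteq[0,1]$. Each ergodic invariant $\mu$ is nonatomic and gives every $X_i$ positive measure. The map $\mu\mapsto\Phi_\mu$ is Borel. Conditional probabilities given null events are taken to be $0$.

By recursion on $t$, we define the Borel map $x\mapsto a(x)|t$ and measures $\lambda_{\mu,t}$ on $(2^t)^\kappa$, Borel in $\mu$. We maintain that, for every $\mu$ and $i$, the histories
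$$H_t(x)=(a(x)|t,\ a(\iota x)|t),\qquad H_{t,i}(b)=(\Phi_\mu(b)_i|t,\ b_i|t)$$
have the same law under $\mu(\cdot\mid X_i)$ and $\lambda_{\mu,t}$, respectively. This is trivial for $t=0$.

By causality, $\Phi_\mu(b)_i(t)$ is a function on $(2^t)^\kappa$. For a history $h$, put
$$q_\mu(i,h)=\lambda_{\mu,t}\big(\Phi_\mu(b)_i(t)=1\ \big|\ H_{t,i}(b)=h\big).$$
Let $X_{i,h}=\{x\in X_i:H_t(x)=h\}$. For $x\in X_{i,h}$, use (T3) to define
$$a(x)(t)=1\iff\mu_x(X_{i,h}\cap[0,x])<q_{\mu_x}(i,h)\,\mu_x(X_{i,h}).$$
Since $\mu$ is nonatomic, this holds on exactly a $q_\mu(i,h)$ fraction of $X_{i,h}$.

The bit $a(\iota x)(t)$ is now defined too. Put
$$p_\mu(i,h,\epsilon)=\mu\big(a(\iota x)(t)=1\ \big|\ x\in X_{i,h},\ a(x)(t)=\epsilon\big).$$
Extend $\lambda_{\mu,t}$ by choosing the bits $b_i(t)$ independently given the past, with $b_i(t)=1$ having probability $p_\mu(i,H_{t,i}(b),\Phi_\mu(b)_i(t))$. The two histories have the same one-step transition probabilities, so their laws agree at time $t+1$.

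Finally, let $\lambda$ be the Kolmogorov limit of the $\lambda_{\mu,t}$. The two laws in the statement agree on all cylinders. ∎

The proof does not require $\iota$ to preserve any measure.

**Theorem 6.** *Suppose that, for some Borel arena, there is a Borel map $T\mapsto\Phi_T$ such that $\Phi_T$ refutes $T$ for every $T\in 2^\kappa$. Then every system has a Borel solution.*

Borel determinacy rules out the hypothesis. What matters is that the proof of the implication uses no determinacy.

*Proof.* Choose a balanced $r:X\to\kappa+\kappa$. By Proposition 4, assume (NF). Split $T_x$ into halves $T^0_x,T^1_x\in2^\kappa$. Put
$$X^0_i=r^{-1}(i),\qquad X^1_i=r^{-1}(\kappa+i),\qquad X^h=\bigcup_iX^h_i.$$
For any $a:X\to W$, the set
$$O=\bigcup_{h,i}\{x\in X^h_i:(a(x),a(\iota x))\in V_{T^h_x,i}\}$$
is independent, by (NF) and $(*)$. We choose $a$ so that $O$ meets every class.

*Stage 0.* Define $a$ on $X^0$ by Lemma 5, with $\Phi_x=\Phi_{T_x^0}$. Let $Y$ be the union of the classes missing $O\cap X^0$.

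Suppose $\mu$ is an ergodic invariant measure concentrated on $Y$. Let $T$ be the almost sure value of $T^0_x$, and take $\lambda$ from Lemma 5. Since $\Phi_T$ refutes $T$, there is an $i$ for which $(\Phi_T(b)_i,b_i)\in V_{T,i}$ has positive $\lambda$-probability. Then $\mu(O\cap X_i^0)>0$, a contradiction.

So $E|Y$ has no invariant measure. Lemma 1(b) gives inner Borel injections $g_i:Y\to X^1_i$ for $i<\kappa$.

*Stage 1.* Each $y\in Y$ runs its own copy of the refutation on the points $g_i(y)$. Put $a=0^\omega$ on $X^1\setminus\bigcup_ig_i(Y)$. By recursion on $t$, define
$$a(g_i(y))(t)=\Phi_{T^1_y}\Big(\big(a(\iota g_j(y))\big)_{j<\kappa}\Big)_i(t).$$
This is well defined because the maps are causal and the $g_i$ are injections with disjoint ranges. Since $\Phi_{T^1_y}$ refutes $T^1_y$, some $g_i(y)$ lies in $O$. Thus $O$ meets every class. ∎

## 6. Refuting a losing strategy

In the game $A\subseteq W$, players $0$ and $1$ alternately choose the bits of $x$. Player $P$ chooses $x(m)$ for $m\equiv P$; all congruences are modulo $2$. Player $P$ wins if $x\in A_P$, where $A_0=A$ and $A_1=W\setminus A$.

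A **gauge** for $A$ is a sequence of ordinal-valued maps $\varphi_n$ on $W$ with the following property. If $y_k\to x$ and each sequence $(\varphi_n(y_k))_k$ is eventually constant, then $y_k\in A\iff x\in A$ for all large $k$.

Every Borel subset of a Cantor space has an integer-valued Borel gauge. This is trivial for clopen sets, and a gauge for a set is also one for its complement. For a union $\bigcup_jB_j$, combine gauges for all the $B_j$ with the map equal to $1+\min\{j:x\in B_j\}$ on the union and $0$ elsewhere.

Fix $A$ and a gauge. For $n\equiv P$, let
$$\psi_n(x)=\big(1_{A_{1-P}}(x),\varphi_0(x),\dots,\varphi_n(x)\big),$$
ordered lexicographically. Define contests indexed by $J=\{\star\}\cup2^{<\omega}$ as follows.

- Board $\star$ is the game $A$. In round $m$, the side congruent to $m$ writes bit $m$.
- On board $p$, where $|p|=n$, the sides build $z^0\supseteq p^\frown0$ and $z^1\supseteq p^\frown1$. In round $m>n$, side $\epsilon$ writes $z^\epsilon(m)$ if $m\equiv n$, and writes $z^{1-\epsilon}(m)$ otherwise. Side $0$ wins exactly when $\psi_n(z^0)\le\psi_n(z^1)$.

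Thus, if side $\epsilon$ wins board $p$, then $\psi_n(z^\epsilon)\le\psi_n(z^{1-\epsilon})$.

These contests use a fixed timetable. Round $m$ occupies $m+1$ consecutive times, in this order:

1. one time for each length $n<m$ with $n\not\equiv m$, in decreasing order;
2. one time for board $\star$;
3. one time for each length $n<m$ with $n\equiv m$, in increasing order.

Board $p$ uses the time assigned to $|p|$. All bits not called for by these rules are ignored.

A prediction $\tau\in2^J$ names a player $\tau(\star)$ and a strategy $p\mapsto\tau(p)$ for that player.

**Lemma 7.** *Let $P=\tau(\star)$. Suppose that $x$ follows the strategy named by $\tau$ and that $x\notin A_P$. Then there is a causal map, depending continuously on $(P,x)$, with which the challenger of $\tau$ always wins some board in $J$.*

*Proof.* Put $n_k=P+2k$ and $p_k=x|n_k$. The champion on board $p_k$ is side $\epsilon_k=x(n_k)$.

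The challenger builds sequences $y_k\supseteq p_k$, where $y_0$ is the play on board $\star$. Call $k$ *active* if $y_k(n_k)\ne x(n_k)$. This will be known at the end of round $n_k$. He maintains two conditions:

- If $k$ is inactive, then $y_{k+1}=y_k$.
- If $k$ is active, then on board $p_k$ we have $z^{1-\epsilon_k}=y_k$ and $z^{\epsilon_k}=y_{k+1}$.

In round $m$, we already have $y_k(m)=x(m)$ whenever $n_k>m$. The remaining values are defined as follows.

*Case $m\equiv P$.* The champion writes $y_0(m)$ on board $\star$. Go through the $k$ with $n_k<m$ in increasing order. If $k$ is active, the challenger writes $y_k(m)$ on board $p_k$, and takes the champion's bit there as $y_{k+1}(m)$. Otherwise he sets $y_{k+1}(m)=y_k(m)$.

*Case $m\not\equiv P$.* Go through the $k$ with $n_k<m$ in decreasing order. For the largest such $k$, the bit $y_{k+1}(m)=x(m)$ is known. If $k$ is active, the challenger writes $y_{k+1}(m)$ on board $p_k$, and takes the champion's bit as $y_k(m)$. Otherwise he sets $y_k(m)=y_{k+1}(m)$. Finally he writes $y_0(m)$ on board $\star$.

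He writes $0$ everywhere else. By the timetable, each bit he writes depends on finitely many bits of $x$ and finitely many strictly earlier bits of the champions. So the map is causal and continuous in $(P,x)$.

Suppose he loses every board. Then $y_0\in A_P$, and
$$\psi_{n_k}(y_{k+1})\le\psi_{n_k}(y_k)\quad\text{for all }k.$$
The first coordinates show that every $y_k$ lies in $A_P$. Lexicographic inequalities pass to initial segments. So for each $j$, the sequence $(\psi_{n_j}(y_k))_{k\ge j}$ is nonincreasing in a well-order, and hence eventually constant. Since $y_k\to x$, the gauge property gives $x\in A_P$, a contradiction. ∎

## 7. Proofs of Theorem A and Corollary B

The implication (1)⇒(2) is immediate, and (2)⇒(3) is Proposition 2.

**(3)⇒(4).** Suppose (4) fails for $B$ and $\mathcal F$. Identify $J$ with $\omega$. Enlarge $\mathcal F$ to contain a constant and the operation taking $\tau\in2^J$ to its strategy. List all $\mathcal F$-terms in the variables $v_0,v_1,\dots$ as $t_0,t_1,\dots$, allowing repetitions, so that $t_k$ uses only variables $v_j$ with $j<k$.

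Let $\kappa=\omega^2$, and view $T\in2^\kappa$ as a sequence of blocks $\tau_k\in2^J$. Let $t_k(T)$ be the value of $t_k$ under $v_j\mapsto\tau_j$. On block $k$, use the contests of §6 for the game $B_{t_k(T)}$, with the gauge obtained by taking sections of a Borel gauge for $B$. These contests depend only on earlier blocks, so they form a Borel arena.

The set $M(T)=\{t_l(T):l\in\omega\}$ is closed under $\mathcal F$ and contains the strategy named by each block. It does not witness (4). So there are $k,l$ such that $t_l(T)$ follows the strategy named by $\tau_k$ and is a loss for player $\tau_k(\star)$ in $B_{t_k(T)}$.

The first such pair is a Borel function of $T$. Apply Lemma 7 on block $k$, and write zeros on the other blocks. This gives a Borel map $T\mapsto\Phi_T$ with $\Phi_T$ refuting $T$. By Theorem 6, (3) fails.

**(4)⇒(1).** This is Marks's argument [M1, M3]. We recall it to check that it uses only (4).

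Suppose $c$ is a Borel coloring of $G_d$ with colors $1,\dots,d$. Let $\Omega$ be the set of $x:\Gamma\to\{0,\dots,d\}$ with $x(g)\ne x(gs_i)$ for all $g,i$. The Schreier multigraph of a nonfree orbit in $\Omega$ has no loops, but contains a cycle, possibly of length two.

By (T1), choose a Borel maximal family of disjoint cycles and direct each one. Let every other nonfree vertex point along a shortest path to these cycles. Give each nonfree vertex the index of its outgoing edge. Together with $c$ on the free part, this defines a Borel $c:\Omega\to\{1,\dots,d\}$ for which $c(x)=c(s_i\cdot x)=i$ never holds.

In the game $\mathcal G(k,i)$, two players build $x\in\Omega$ with $x(1)=k$. In round $n\ge1$, the first player labels the reduced words of length $n$ beginning with $s_i$. The second player then labels the other words of length $n$. The second player wins if $c(x)=i$.

Code these finitely many games as binary games, indexed by computable reals. Apply (4) with $\mathcal F$ the set of total computable operations. Below, "winning" refers to strategies and plays in the resulting $M$.

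For fixed $k$, the first player cannot have winning strategies for all $i$. Otherwise, running them together, one on each branch, would produce $x$ with $c(x)\ne i$ for every $i$. So the second player wins some $\mathcal G(k,i)$.

There are $d+1$ values of $k$, so two values $k\ne l$ have the same $i$. Put $x(1)=k$ and $x(s_i)=l$, and run the two winning strategies against each other on the two sides of this edge. The result satisfies $c(x)=c(s_i\cdot x)=i$, a contradiction. Each play used here is obtained from finitely many strategies by a total computable operation, so it lies in $M$.

**The base theory.** The preceding proofs, and the standard proofs of (T1)–(T4), concern only reals, Borel codes, coded measures and countable sequences of these. They use comprehension and dependent choice for such objects, and no determinacy. They therefore take place in $\mathsf Z_2$ with the scheme of dependent choices.

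That theory is conservative over $\mathsf Z_2$ for $\Pi^1_4$ sentences [S, §VII.6]. Statements (1) and (4) are $\Pi^1_2$, and (2) and (3) are $\Sigma^1_3$. So their equivalence is provable in $\mathsf Z_2$. ∎

**Proof of Corollary B.** We use the following consequence of [AK, Theorem 1.4], which refines results of Friedman and Martin: for recursive $\gamma\ge1$, over $\mathsf{RCA}_0$, determinacy for differences of $\Sigma^0_{1+\gamma+2}$ sets implies that $\mathsf{KP}^\gamma$ has a $\beta$-model.

Assume (4), and let $\alpha=\gamma+\omega$. Let the sections of $B$ be the binary codings of the $\mathbf\Sigma^0_\alpha$ games on $\omega$, indexed by their codes. Let $\mathcal F$ contain the join, the $(\alpha+1)$-st jump, and all Turing functionals, with a default value where they diverge.

The resulting $M$ is an $\omega$-model of $\mathsf{ACA}_0$. It evaluates these codes correctly, so it satisfies $\mathbf\Sigma^0_\alpha$ determinacy. Hence it satisfies $\mathrm{Con}(\mathsf{KP}^\gamma)$. This sentence is arithmetic, so it is true.

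Thus $\mathsf Z_2$, together with the well-foundedness of $\gamma$ and any of (1)–(3), proves $\mathrm{Con}(\mathsf{KP}^\gamma)$. Since $\mathsf{KP}^\gamma$ includes $\mathsf Z_2$, Gödel's second incompleteness theorem shows that it proves none of (1)–(3).

For $\mathsf{ZC}$, take $\gamma=\omega+1$. The theory $\mathsf{KP}^{\omega+1}$ interprets $\mathsf{ZC}$, so $\mathsf{ZC}$ together with any of (1)–(3) proves $\mathrm{Con}(\mathsf{ZC})$. ∎

## 8. Proof of Theorem C

The implications (1)⇒(2)⇒(3) hold at every level, by Proposition 2. Determinacy at a given level implies (1) at that level, by Marks's argument above. It remains to derive determinacy from (3).

We argue by induction. Fix $n\ge0$ and write
$$\mathbf\Pi=\mathbf\Pi^1_{2n+1},\qquad\mathbf\Delta=\mathbf\Delta^1_{2n+2}.$$
**Assume that some system has no solution in $\mathbf\Delta$.** If $n\ge1$, the induction hypothesis gives $\mathbf\Delta^1_{2n}$ determinacy. We must prove $\mathbf\Delta$ determinacy. For projective pointclasses, it suffices to treat binary games.

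We use two classical theorems.

- For $n\ge1$, $\mathbf\Delta^1_{2n}$ determinacy implies $\mathbf\Pi^1_{2n}$ determinacy (Martin; see [KS]).
- Under $\mathbf\Delta^1_{2n}$ determinacy, or outright if $n=0$, the class $\mathbf\Pi$ has the scale and uniformization properties [Mo, 4E, 6C]. Consequently every $\mathbf\Sigma^1_{2n+2}$ relation with nonempty sections has a $\mathbf\Delta$ selector.

Recall that a $\mathbf\Pi$-scale on $C$ is a sequence of ordinal-valued maps $\rho_j$ on $C$ with two properties that we need. The relations $\rho_j(c)\le\rho_j(c')$ and $\rho_j(c)<\rho_j(c')$ on $C^2$ are in $\mathbf\Pi$. Also, if $c_k\in C$, $c_k\to c$, and each $\rho_j(c_k)$ is eventually constant, then $c\in C$ and $\rho_j(c)\le\lim_k\rho_j(c_k)$.

The first lemma is the standard unfolded covering argument; compare [Ke, 36.20].

**Lemma 8.** *Assume $\mathbf\Pi^1_m$ determinacy, where $m\ge1$. Let $\nu$ be a measure on $W$, and let $C\subseteq W^2$ be $\mathbf\Sigma^1_{m+1}$ with non-null projection. Then $C$ contains the graph of a Borel function on a set of positive measure. Moreover, all $\mathbf\Sigma^1_{m+1}$ sets are universally measurable.*

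*Proof.* Absorbing a quantifier into the second coordinate, assume $C\in\mathbf\Pi^1_m$. Let $\delta>0$ be less than the outer measure of its projection. In round $k$, player I plays bits $x(k),y(k)$. Player II then plays a clopen set $U_k$ with $\nu(U_k)\le\delta8^{-k-1}$. Player I wins if $(x,y)\in C$ and $x\notin\bigcup_kU_k$.

If II had a winning strategy, all its answers together would cover the projection. There are at most $4^{k+1}$ answers in round $k$, so their total measure would be at most $\delta$. Hence I has a winning strategy.

The pairs it produces form an analytic subset of $C$. The projection of this subset is non-null, since II can cover any null set by a legal sequence of moves. The Jankov–von Neumann theorem now gives the function.

For the last assertion, remove from a $\mathbf\Sigma^1_{m+1}$ set a Borel subset of maximal measure. The remainder is null, by the first assertion applied to its product with $W$. ∎

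A **witness** for $A\subseteq W$ is a universally measurable function $u:W\to\omega^\omega$, with graph in $\mathbf\Pi$, such that $x\in A\iff u(x)(0)=1$.

**Lemma 9.** *Every $\mathbf\Sigma^1_{2n+1}$ set $A\subseteq W$ has a witness.*

*Proof.* The set $A$ is universally measurable, classically if $n=0$ and by Lemma 8 otherwise. It suffices to find a universally measurable $y:A\to\omega^\omega$ with graph in $\mathbf\Pi$. We then put $u(x)=1^\frown y(x)$ on $A$ and $u(x)=0^\omega$ elsewhere.

If $n=0$, write $A$ as the projection of a closed subset of $W\times\omega^\omega$. Let $y(x)$ be the leftmost point of the section at $x$. This function has coanalytic graph and is measurable for the $\sigma$-algebra generated by the analytic sets.

If $n\ge1$, write $A$ as the projection of a $\mathbf\Pi^1_{2n}$ set $C\subseteq W^2$, and take a $\mathbf\Pi$-scale on $C$. In the lexicographic order, put
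$$\chi_j(x,y)=(\rho_0(x,y),y(0),\dots,\rho_j(x,y),y(j)),\qquad m_j(x)=\min_{y\in C_x}\chi_j(x,y).$$
Since $C\in\mathbf\Delta^1_{2n+1}$, the prewellorder of $C$ given by $\chi_j$ is $\mathbf\Delta^1_{2n+1}$.

For $x\in A$, points attaining $m_0(x),m_1(x),\dots$ converge. By the scale property, their limit $y(x)$ is the unique point of $C_x$ attaining all these minima. This description puts the graph of $y$ in $\mathbf\Pi$.

Fix $j$ and a measure $\nu$. The value $m_j(x)$ determines $y(x)(j)$. By exhaustion, it suffices to show that every non-null Borel $D\subseteq A$ has a subset of positive measure on which $m_j$ is constant.

Identify the values of $\chi_j$ with ordinals. Let $\eta$ be least such that $\{x\in D:m_j(x)<\eta\}$ is non-null. Apply Lemma 8 to the $\mathbf\Delta^1_{2n+1}$ set
$$\{(x,y)\in C:x\in D,\ \chi_j(x,y)<\eta\}$$
to get a Borel function $f$. The prewellorder of its domain by $\chi_j(x,f(x))$ is $\nu\times\nu$-measurable.

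Some level $\xi<\eta$ of this prewellorder has positive measure. Otherwise, on its shortest non-null initial segment, every set $\{x':x'\preceq x\}$ would be null, and Fubini's theorem would make the square of that segment null. On level $\xi$ we have $m_j\le\xi$. By minimality of $\eta$, we have $m_j=\xi$ almost everywhere on that level. ∎

**Proposition 10.** *Every $A\subseteq W$ with a witness is determined.*

*Proof.* Let $u$ be a witness, and take a $\mathbf\Pi$-scale on its graph. The maps $x\mapsto u(x)(j)$ and $x\mapsto\rho_j(x,u(x))$ together form a gauge for $A$. Indeed, if they stabilize along $y_k\to x$, the scale property gives $u(y_k)\to u(x)$. Use the contests of §6 as an arena, identifying $J$ with $\kappa=\omega$.

*Step 1: selecting compact sets of wins.* A board reads two sequences $z^0,z^1$ continuously from $(a,b)$; on board $\star$, take both to be the play. Let $D(T,i,a,b,v)$ say that $v=(u(z^0),u(z^1))$ and that the challenger wins. This relation is in $\mathbf\Pi$, because the graph of $u$ and both the strict and non-strict scale comparisons are in $\mathbf\Pi$.

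Let $\nu$ be a measure on $W^2$. By Lusin's theorem, almost all of $W^2$ is covered by countably many compact sets on which $(u(z^0),u(z^1))$ is continuous. On each of them $V_{T,i}$ is in $\mathbf\Pi$, and hence measurable. So $V_{T,i}$ is $\nu$-measurable.

If $\nu(V_{T,i})>0$, it follows that there are a compact $K$ and a continuous $f:W^2\to(\omega^\omega)^2$ with
$$\nu(K)>0\quad\text{and}\quad\forall(a,b)\in K\ \ D(T,i,a,b,f(a,b)).$$
Here $f$ is extended from $K$ by a retraction. This condition on $(T,i,\nu,K,f)$ is in $\mathbf\Pi$.

Uniformization now gives a partial function with $\mathbf\Pi$ graph that does the following. Given $T$ and measures $(\nu_i)_{i<\omega}$ such that some $\nu_i(V_{T,i})$ is positive, it selects $(i,K,f)$ with $K\subseteq V_{T,i}$ and $\nu_i(K)>0$.

*Step 2: playing Stage 0.* Suppose $A$ is not determined. Since $A\in\mathbf\Delta$, there is a $\mathbf\Delta$ function assigning to each $T$ a losing play of the strategy it names. By Lemma 7, there is a $\mathbf\Delta$ map $T\mapsto\Phi_T$ with $\Phi_T$ refuting $T$.

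Take any system, and set up $r$, $T^h_x$, $X^h_i$ and $O$ as in Theorem 6. Decorate by $x\mapsto\Phi_{T^0_x}$, keeping only the $E$-invariant decorations. Let $e:X\to\tilde X$ be the resulting $\mathbf\Delta$ embedding.

On $\tilde X$, the assignment $\Phi_{(x,\xi)}=\xi(x)$ is invariant and Borel. Lemma 5 therefore gives a Borel map $\tilde a$ on $\tilde X^0$. Put $a=\tilde a\circ e$ on $X^0$.

For $z\in\tilde X$, let $\nu_{z,i}$ be the law of $(\tilde a,\tilde a\circ\iota)$ under $\mu_z(\cdot\mid\tilde X^0_i)$. Let
$$N=\{z:\Phi_z\ne\Phi_{\mu_z}\}.$$
This invariant Borel set is null for every ergodic invariant measure. If $\tilde X$ has no invariant measure, take $N=\tilde X$ instead.

Suppose $e(x)\notin N$. By Lemma 5, the measures $\nu_{e(x),i}$ are the laws of the boards in a random run of $\Phi_{T^0_x}$. So some $\nu_{e(x),i}(V_{T^0_x,i})$ is positive. Step 1 gives an invariant $\mathbf\Delta$ function $x\mapsto(i_x,K_x)$ such that
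$$K_x\subseteq V_{T^0_x,i_x},\qquad\nu_{e(x),i_x}(K_x)>0.$$
Extend it by a constant where $e(x)\in N$.

*Step 3: the remaining classes.* Let $Z$ be the Borel set of triples $(z,i,K)$ satisfying at least one of these conditions:

- $z\in N$;
- $\nu_{z,i}(K)>0$, but no $z'\in\tilde X^0_i$ in the class of $z$ has $(\tilde a(z'),\tilde a(\iota z'))\in K$.

Lift $E$ to $Z$ by keeping $(i,K)$ fixed. This relation has no invariant measure. Indeed, an ergodic one would have $(i,K)$ constant, and would give an ergodic invariant $\mu$ on $\tilde X$. The first condition is $\mu$-null. So is the second: if $K$ has positive probability, ergodicity implies that almost every class contains such a $z'$.

The lift of $r$ to $Z$ is balanced, so Lemma 1(b) applies to $Z$. Put
$$Y=\{x:(e(x),i_x,K_x)\in Z\}.$$
This is an invariant set in $\mathbf\Delta$. The map $x\mapsto(e(x),i_x,K_x)$ sends classes bijectively onto classes. Pulling back along it gives inner $\mathbf\Delta$ injections $g_i:Y\to X_i^1$.

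If $x\notin Y$, its class contains a point of $X^0_{i_x}$ whose play lies in $K_x$. So that class meets $O$. Stage 1 of Theorem 6 handles the classes in $Y$. That recursion stays in $\mathbf\Delta$, and the winning relation is in $\mathbf\Delta$, so $O\in\mathbf\Delta$.

Thus every system has a solution in $\mathbf\Delta$, contrary to our assumption. ∎

Lemma 9 and Proposition 10 give $\mathbf\Sigma^1_{2n+1}$ determinacy, and hence $\mathbf\Pi$ determinacy. By Lemma 8, all sets in $\mathbf\Delta$ are universally measurable.

Finally, let $A\in\mathbf\Delta$. Write $A$ and its complement as projections of $\mathbf\Pi$ sets, and uniformize both in $\mathbf\Pi$. Prefix the selected real by $1$ on $A$ and by $0$ on its complement. The resulting total function has $\mathbf\Pi$ graph. It is therefore a $\mathbf\Delta$ function, and so universally measurable. Thus it is a witness for $A$, and Proposition 10 shows that $A$ is determined. This completes the induction and proves Theorem C. ∎
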